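\documentclass{amsart}
\usepackage{amssymb, amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{example}[thm]{Example}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\av}{av}

\begin{document}

\title{A Hermitian proof of the bound on the number of special fibers
in a pencil of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A theorem of Yuzvinsky concerns pencils of plane curves of degree $d>1$ with
irreducible generic fiber and three completely reducible fibers. It states that
there is room for only one further special fiber, and that if this fiber is
present then it consists of lines and the base has $d^2$ points. We prove the
theorem by linear algebra, computing a sum of squared cosines in two ways.
The case of equality also shows that the pencil is then the Hesse pencil.
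\end{abstract}

\maketitle

\section{Introduction}
Throughout this note $\mathcal P$ is a pencil of curves of degree $d>1$ in the
complex projective plane, and its generic member (fiber) is irreducible.
A fiber is \emph{completely reducible} if all its components are lines. It is
\emph{special} if each of its components is a line or has multiplicity at least
two. Fibers of the first kind govern the resonance varieties of line
arrangements \cite{FY}, and those of the second kind occur in the study of
characteristic varieties \cite{Di}.

Pereira and Yuzvinsky \cite{PY} bounded the number of completely reducible
fibers by five. Stipins \cite{St} lowered the bound to four for nets, that is,
for pencils with $d^2$ base points. Yuzvinsky \cite[Theorem 3.1]{Yu} removed
this restriction and allowed special fibers. His argument applies the theorems
of Max Noether and Chasles to the Hessians of the fibers. (We were unable to
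verify its Proposition 2.12, where Chasles' theorem is used for a pencil with a
zero generator.) Later Korchm\'aros, Nagy and Pace \cite{KNP} found a short
proof for nets, based on cross-ratios. It does not treat multiple base points
or special fibers.

Our aim is to prove Yuzvinsky's theorem in full (Theorem \ref{main}) without
Hessians. We choose a Hermitian product on linear forms and average
$|\langle a,b\rangle|^2$ over the pairs of unit linear factors of different
fibers. For a suitable product this average is at most $1/3$. On the other
hand, if there are four fibers then the average over the pairs meeting at any
one base point is at least $1/3$, and if there are five it is larger. For
completely reducible fibers this is the whole argument. A non-linear component
of a special fiber requires one more inequality, about binary forms
(Proposition \ref{binary}). Its proof is the only lengthy computation here.

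The case of equality gives a negative answer to the problem that closes
\cite{Yu}: four completely reducible fibers occur only in the Hesse pencil
(Corollary \ref{hesse}). For nets, a proof of this by signatures of branched
covers was proposed in the preprint \cite{BK}, which we do not use.

Several ideas are borrowed. The closest work is that of de Borbon and Panov
\cite{BP}. They prove an inequality of Hirzebruch type by comparing the same
squared cosines globally and at the multiple points of an arrangement. What we
add to their method is to separate out the pairs that lie in one fiber.
The Hermitian product of Lemma \ref{balance} goes back to \cite{KN,Fo}, and a
related scaling was applied to incidence problems in \cite{DSW}. Lemma
\ref{base}(i) appears in \cite{FY,Yu}. Corollary \ref{hesse} uses the constancy
of the cross-ratio from \cite{KNP} and the dimension count for mutually
unbiased bases from \cite{WF}. All these facts are reproved below.

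\section{Angles between the lines of a pencil}
We use the same letter for a curve and its equation. Fix $k\geq4$ distinct
fibers $F_1,\dots,F_k$ such that $F_k$ is special and the others are completely
reducible. Scale them so that $F_1+F_2+F_3=0$. Distinct fibers have no common
component, so the base $B=F_1\cap F_2$ is finite. Every component of every
fiber meets $B$.

\begin{lemma}\label{base}
Let $P\in B$.

(i) There are coprime binary forms $f_1,f_2$ of the same degree $m_P$ such that
the tangent cone of each fiber $\alpha F_1+\beta F_2$ at $P$ is
$\alpha f_1+\beta f_2$.

(ii) $m_P\leq d/2$.
\end{lemma}
\begin{proof}
In affine coordinates centered at $P$ write $F_i=f_iG_i$ for $i\leq3$, where
$f_i$ is the product of the factors vanishing at $P$ and $G_i(P)=1$. The $f_i$
are non-constant and pairwise coprime. So the lowest terms of $F_1+F_2+F_3$ can
cancel only if the three degrees agree and $f_1+f_2+f_3=0$. This gives (i).

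Now $f_1(G_1-G_3)=f_2(G_3-G_2)$, so $f_2$ divides $G_1-G_3$, which has degree at
most $d-m_P$. If $m_P>d/2$ then $G_1=G_2=G_3$. As the fibers have no common
component, $F_1$ and $F_2$ then consist of lines through $P$. Hence so does the
generic fiber, a contradiction.
\end{proof}

Let $V\cong\mathbb C^3$ be the space of linear forms. Let $\mathcal A_i$ be the
list of the linear factors of $F_i$, repeated according to multiplicity. Given
a Hermitian product on $V$, denote by $\pi_a$ the orthogonal projection onto
$\mathbb Ca$ and put
$$T_i=\sum_{a\in\mathcal A_i}\bigl(\pi_a-\tfrac13I\bigr).$$

\begin{lemma}\label{balance}
There is a Hermitian product on $V$ for which $T_1+\dots+T_k=0$.
\end{lemma}
\begin{proof}
The lists contain $N=(k-1)d+|\mathcal A_k|$ forms in all. By Lemma \ref{base}
a line occurs at most $d/2<N/3$ times. Also, fewer than $2N/3$ of the forms
vanish at any one point. Indeed, off $B$ their number is at most $d$. On $B$ it
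is at most $kd/2\leq2(k-1)d/3$, which suffices if $\mathcal A_k\neq\emptyset$,
and it is at most $(k-1)d/2$ if $\mathcal A_k=\emptyset$.

Consider $\Phi(H)=\sum_a\log(a^*Ha)$ on the positive definite Hermitian
matrices of determinant $1$. Take a sequence of such matrices going to
infinity, with eigenvalues $e^{t_1}\geq e^{t_2}\geq e^{t_3}$. Passing to a
subsequence, we may assume that their orthonormal eigenbases converge. In the
limit basis, $N_1>N/3$ of the forms have a non-zero first coordinate, and
$N_2>2N/3$ have a non-zero first or second coordinate. As $t_1+t_2+t_3=0$,
$$\Phi\geq(N_1-\tfrac N3)(t_1-t_2)+(N_2-\tfrac{2N}3)(t_2-t_3)-O(1)\to\infty .$$
So $\Phi$ attains a minimum. For the minimizing product, differentiation gives
$\sum_a\tr(Y\pi_a)=0$ for every traceless self-adjoint $Y$. Thus $\sum_a\pi_a$
is scalar.
\end{proof}

We fix this product from now on. The forms vanishing at a point $P\in B$ make
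up a Hermitian plane $W\subset V$, and $\mathbb P(W)$ is a round sphere.
Explicitly, let $x,y$ be an orthonormal basis of $W$. To a non-zero multiple
$a$ of $x\cos\frac\theta2+y\,e^{i\varphi}\sin\frac\theta2$ we attach the unit
vector $\hat a=(\sin\theta\cos\varphi,\sin\theta\sin\varphi,\cos\theta)$ in
$\mathbb R^3$. For unit $a,b,c\in W$ one has the standard identities
\begin{equation}\label{sphere}
\begin{aligned}
2|\langle a,b\rangle|^2&=1+\hat a\cdot\hat b,\\
4\operatorname{Re}\bigl(\langle a,b\rangle\langle b,c\rangle\langle c,a\rangle\bigr)
&=1+\hat a\cdot\hat b+\hat b\cdot\hat c+\hat c\cdot\hat a .
\end{aligned}
\end{equation}
Let $n_i$ be the number of forms $a\in\mathcal A_i$ vanishing at $P$, and let
$s_i$ be the sum of their vectors $\hat a$. Thus $|s_i|\leq n_i\leq m_P$, and
$n_i=m_P$ for $i<k$. Put
$$E_P=\sum_{i<j}\bigl(\tfrac13n_in_j+s_i\cdot s_j\bigr).$$

\begin{prop}\label{count}
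(i) $\sum_{P\in B}E_P=-\sum_i\tr T_i^2\leq0$.

(ii) If no non-linear component of $F_k$ passes through $P$ then
$$2E_P=\tfrac13k(k-4)m_P^2+\Bigl|\sum_is_i\Bigr|^2
+\sum_i\bigl(m_P^2-|s_i|^2\bigr)\geq0 .$$
\end{prop}
\begin{proof}
By Lemma \ref{balance},
$$-\sum_i\tr T_i^2=2\sum_{i<j}\tr T_iT_j
=\sum_{i<j}\ \sum_{a\in\mathcal A_i,\,b\in\mathcal A_j}
\bigl(2|\langle a,b\rangle|^2-\tfrac23\bigr),$$
where the forms are scaled to length $1$. The lines $a$ and $b$ meet at exactly
one point, and it lies in $B$. There the summand equals
$\frac13+\hat a\cdot\hat b$. This proves (i). In (ii) all $n_i$ equal $m_P$,
and it is enough to expand $|\sum s_i|^2$.
\end{proof}

A reader interested only in completely reducible fibers can now go to
Section~3. The remainder of this section shows that $E_P>0$ on a non-linear
component.

Write a non-zero binary form of degree $m$ as $f=c\,a_1\cdots a_m$ with
$c\in\mathbb C$ and unit $a_j\in W$. Define its \emph{size} and its
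\emph{center} by
$$\kappa_f=|c|^{2/m},\qquad p_f=\av\hat a_j ,$$
where $\av$ is the average over $j=1,\dots,m$.

\begin{lemma}\label{schur}
Let $f,g,h$ be non-zero binary forms of degree $m\geq2$ with $f+g+h=0$, and let
$w\in\mathbb R^3$ be a unit vector. Then
\begin{equation}\label{first}
\kappa_f(1+p_f\cdot w)+\kappa_g(1+p_g\cdot w)\geq
\kappa_h(1+p_h\cdot w)-\tfrac34(\kappa_f+\kappa_g)(1-p_h\cdot w).
\end{equation}
If $m\geq3$ and $\kappa_f+\kappa_g=1$ then also
\begin{equation}\label{second}
(p_h-\kappa_fp_f-\kappa_gp_g)\cdot w\leq2(1-\kappa_h)
+\kappa_f\kappa_g\bigl(\tfrac12(1+p_f\cdot p_g)-(p_f+p_g)\cdot w\bigr).
\end{equation}
\end{lemma}
\begin{proof}
Write $f=a_1\cdots a_m$ and $g=(-1)^{m-1}b_1\cdots b_m$ with $|a_j|^2=\kappa_f$
and $|b_j|^2=\kappa_g$. Indices are taken modulo $m$. The number
$q=\av\hat a_{j+1}\cdot\hat b_j$ has mean $p_f\cdot p_g$ over the cyclic
renumberings of the $a_j$, so we may assume $q\leq p_f\cdot p_g$.

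Let $M$ be the $m\times m$ matrix with $M_{jj}=a_j$, $M_{j,j+1}=b_j$ and zeros
elsewhere. Then $\det M=-h$. Take an orthonormal basis $x,y$ of $W$ with
$\hat x=w$, and write $M=Cx+Dy$ with scalar matrices $C,D$. Then
$$S:=CC^*+DD^*=(\kappa_f+\kappa_g)I+X,$$
where $X$ is the sum of the matrix with entries $\langle b_j,a_{j+1}\rangle$ in
the positions $(j,j+1)$ and of its adjoint. So $\tr X=0$ and
$\|X\|\leq2\sqrt{\kappa_f\kappa_g}\leq\kappa_f+\kappa_g$. Put $\tau=\frac1m\tr$
and $Y=CC^*$. Then $0\leq Y\leq S$, and $2\tau(Y)$ is the left side of
\eqref{first}.

Let $\Omega$ be positive definite of determinant $1$. By the generalized Schur
decomposition \cite[Theorem 7.7.1]{GV}, any two square complex matrices become
upper triangular after multiplication by one unitary matrix on the left and one
on the right. Apply this to $\Omega^{1/2}C$ and $\Omega^{1/2}D$. It makes
$\Omega^{1/2}M$ triangular, with diagonal entries $c_j\in W$ whose product is
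$h$ up to a factor of modulus $1$. Put $\rho_j=|c_j|^2$ and
$\theta_j=\frac12(1+\hat c_j\cdot w)\in[0,1]$. Then
\begin{equation}\label{diag}
\av\log\rho_j=\log\kappa_h,\qquad
\rho_j\leq\|\Omega^{1/2}S\Omega^{1/2}\|,\qquad
\av\rho_j\theta_j\leq\tau(\Omega Y).
\end{equation}
The first inequality holds because $c_j$ is no longer than its row. The second
holds because $\rho_j\theta_j=|\langle c_j,x\rangle|^2$ is the squared modulus
of a diagonal entry of the triangular form of $\Omega^{1/2}C$. Note also that
$2\av\theta_j=1+p_h\cdot w$.

First take $\Omega=I$. Then
$\kappa_h\log(\rho_j/\kappa_h)\leq\rho_j/e\leq\frac34(\kappa_f+\kappa_g)$, since
$2/e<3/4$. Using $\rho_j\geq\kappa_h+\kappa_h\log(\rho_j/\kappa_h)$ and
$\av\log(\rho_j/\kappa_h)=0$, we get
\begin{align*}
\tau(Y)\geq\av\rho_j\theta_j
&\geq\kappa_h\av\theta_j-\av\bigl((1-\theta_j)\,\kappa_h\log(\rho_j/\kappa_h)\bigr)\\
&\geq\kappa_h\av\theta_j-\tfrac34(\kappa_f+\kappa_g)\av(1-\theta_j).
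\end{align*}
This is \eqref{first}.

For \eqref{second} we have $S=I+X$, and we take $\Omega=e^{-X}$. For
$|t|\leq1$,
\begin{equation}\label{exp}
1-(1+t)e^{-t}=t^2\int_0^1se^{-st}\,ds\geq(1-2/e)\,t^2\geq\tfrac14t^2 .
\end{equation}
So $\rho_j\leq1$ by \eqref{diag}. As $\av\rho_j\geq\kappa_h$, this gives
$\tau(\Omega Y)\geq\kappa_h-\av(1-\theta_j)$. On the other hand
$e^{-X}-I+X\geq0$ and $Y\leq I+X$, so by \eqref{exp}
$$\tau(\Omega Y)-\tau(Y)+\tau(XY)\leq\tau\bigl((e^{-X}-I+X)(I+X)\bigr)
\leq\tfrac34\tau(X^2).$$
Since $m\geq3$, we have $X_{j,j+1}=\langle b_j,a_{j+1}\rangle$ and
$Y_{j,j+1}=\langle b_j,x\rangle\langle x,a_{j+1}\rangle$. Hence \eqref{sphere}
yields
$$\tau(X^2)=\kappa_f\kappa_g(1+q),\qquad
\tau(XY)=\tfrac12\kappa_f\kappa_g\bigl(1+q+(p_f+p_g)\cdot w\bigr).$$
Comparing the two bounds for $\tau(\Omega Y)$ and using $q\leq p_f\cdot p_g$,
we obtain \eqref{second}.
\end{proof}

\begin{prop}\label{binary}
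Let $f_1,f_2,f_3$ be pairwise coprime binary forms of degree $m$ with sum zero
and with centers $p_1,p_2,p_3$. If a fourth member of their pencil has a
multiple factor, then
$$\Psi:=1+p_1\cdot p_2+p_1\cdot p_3+p_2\cdot p_3>0 .$$
\end{prop}
\begin{proof}
Clearly $m\geq2$. Moreover at most one $p_i$ is a unit vector. Otherwise two of
the $f_i$ would be powers $a^m,b^m$, and the remaining members
$\alpha a^m+\beta b^m$ would have no multiple factors. There are two cases.

(i) $m=2$. The pencil contains two squares, given by the ramification points of
$f_1/f_2$. In a suitable orthonormal basis they are $(x\pm\varepsilon y)^2$ with
$0<\varepsilon\leq1$. The members are then $xy$, whose center is $0$, and
$(x+\zeta y)(x+\zeta'y)$ with $\zeta\zeta'=\varepsilon^2$. The two factors of
the latter have spherical coordinates $(\xi\pm\eta,\pm\varphi)$, where
$\cos\xi=b\cos\eta$ and $b=(1-\varepsilon^2)/(1+\varepsilon^2)$. So its center is
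$$(\sin\xi\cos\eta\cos\varphi,\ b\cos\eta\sin\eta\sin\varphi,\ b\cos^2\eta).$$
The square of the first coordinate is at most
$(1-b^2)\cos^2\eta+b^2\cos^2\eta\sin^2\eta\leq1-\frac34b^2$. The square of the
second is at most $\frac14b^2$, and the third is non-negative. Real numbers with
$|t_i|\leq r$ satisfy $\sum_{i<j}t_it_j\geq-r^2$, because
$$2r\Bigl(r^2+\sum_{i<j}t_it_j\Bigr)=\prod_{i=1}^3(r+t_i)+\prod_{i=1}^3(r-t_i).$$
Working one coordinate at a time we get $\Psi\geq b^2/2$. If $b=0$ then
$p_i=(t_i,0,0)$, and the same identity with $r=1$ gives $\Psi>0$, since at most
one $t_i$ is $\pm1$.

(ii) $m\geq3$. Renumber the forms and scale them by a common factor so that
their sizes satisfy $\kappa_2\leq\kappa_1\leq\kappa_3$ and $\kappa_1+\kappa_2=1$.
Write $\kappa_1=\lambda$, $\kappa_2=\mu$ and $\kappa_3=1-\delta$, so that
$\delta\leq\mu\leq\frac12$. Put
$$r_i=|p_i|,\quad u=2-r_1^2-r_2^2,\quad\sigma=|p_1+p_2|,\quad
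t=1+p_1\cdot p_2=\tfrac12(\sigma^2+u).$$
Here $u>0$, hence $t>0$. Suppose that $\Psi\leq0$, that is,
$p_3\cdot(p_1+p_2)\leq-t$. Then $t\leq\sigma$. We shall bound $\delta$ from both
sides.

Apply \eqref{second} with $h=f_3$ and $w=-(p_1+p_2)/\sigma$. Its left side is at
least
$$\frac{t+\lambda r_1^2+\mu r_2^2+p_1\cdot p_2}{\sigma}
=\sigma+\frac{\mu(1-r_1^2)+\lambda(1-r_2^2)}{\sigma}
\geq\sigma+\frac{\mu u}{\sigma},$$
and its right side is at most $2\delta+\frac32\lambda\mu\sigma$. With
$\gamma=1-\frac32\lambda\mu$ and $v=\mu u/\sigma>0$ this reads
\begin{equation}\label{lower}
\gamma\sigma+v\leq2\delta .
\end{equation}

Next, for $i=1,2$ apply \eqref{first} with $h=f_i$ and with $w$ chosen so that
$p_i=r_iw$. After multiplication by $r_i$ it becomes
$$\kappa_{3-i}\,p_1\cdot p_2+\kappa_3\,p_i\cdot p_3\geq
\beta_i-(1-r_i)(\beta_i+\alpha_ir_i),$$
where $\beta_i=3\kappa_i-2+\delta$ and $\alpha_i=\frac14(\kappa_i+6-3\delta)$.
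We have $\beta_i\leq1\leq\alpha_i$, $\kappa_i\leq1-\mu$ and $\delta\leq\mu$, so
$$(1-r_i)(\beta_i+\alpha_ir_i)\leq\tfrac12(\alpha_i+\beta_i)(1-r_i^2)
\leq(\tfrac{11}8-\tfrac32\mu)(1-r_i^2).$$
Add the inequalities for $i=1$ and $i=2$. The left sides sum to at most
$t-1-(1-\delta)t=\delta t-1$, while $\beta_1+\beta_2=2\delta-1$. As
$\delta t\leq\frac12\mu(\sigma^2+u)$, we obtain
\begin{equation}\label{upper}
2\delta\leq(\tfrac{11}8-\mu)u+\tfrac12\mu\sigma^2 .
\end{equation}

By \eqref{lower}, $(\gamma\sigma+v)^2\leq4\delta^2\leq4\mu\delta$. So
\eqref{upper} gives
$$(\gamma\sigma+v)^2-\mu^2\sigma^2\leq(\tfrac{11}4-2\mu)\,\sigma v .$$
But $\gamma\geq\frac58\geq\frac54\mu$, so that
$\gamma^2-\mu^2\geq(\gamma-\frac12\mu)^2$, and the left side is at least
$$(\gamma-\tfrac12\mu)^2\sigma^2+v^2+2\gamma\sigma v\geq(4\gamma-\mu)\,\sigma v .$$
Therefore $4\gamma-\mu\leq\frac{11}4-2\mu$, that is, $6\mu^2-5\mu+\frac54\leq0$.
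This quadratic has negative discriminant, a contradiction.
\end{proof}

The multiple factor cannot be omitted from the hypotheses.
\begin{example}
Let $\omega=e^{2\pi i/3}$. The linear forms $\omega^jx+\omega^{-j}y$, $j=1,2,3$,
have sum zero. Their centers form an equilateral triangle on the equator, and
$\Psi=-\frac12$.
\end{example}

\begin{cor}\label{special}
If $k=4$ and a non-linear component of $F_4$ passes through $P\in B$, then
$E_P>0$.
\end{cor}
\begin{proof}
This component is multiple, so the tangent cone of $F_4$ at $P$ has a multiple
factor. Put $m=m_P$. By Lemma \ref{base}, Proposition \ref{binary} applies to
the tangent cones of $F_1,F_2,F_3$, whose centers are $s_i/m$. With
$s=s_1+s_2+s_3$ we have
$$E_P=m^2\Psi+n_4m+s_4\cdot s\geq m^2\Psi-n_4(|s|-m).$$
This is positive if $|s|\leq m$. If $|s|>m$ it is positive as well, because
$$2m^2\Psi=2m^2+|s|^2-\sum_{i\leq3}|s_i|^2\geq|s|^2-m^2>2n_4(|s|-m).\qedhere$$
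\end{proof}

\section{The main result}

We can now prove the theorem of \cite{Yu}.

\begin{thm}\label{main}
Suppose that a pencil $\mathcal P$ of plane curves of degree $d>1$ has
irreducible generic fiber and completely reducible fibers $F_1,F_2,F_3$. Then

(i) at most one other fiber of $\mathcal P$ is special;

(ii) if there is such a fiber then it is completely reducible, and any two
fibers meet transversally, so that $|B|=d^2$.
\end{thm}
\begin{proof}
We begin with (ii). Let $F_4$ be another special fiber and take $k=4$. By
Proposition \ref{count} and Corollary \ref{special}, the numbers $E_P$ are
non-negative and their sum is at most $0$. So they all vanish. A non-linear
component of $F_4$ would contain a base point, and $E_P$ would be positive
there. Hence $F_4$ is completely reducible. Proposition \ref{count} now gives,
for all $i$ and all $P\in B$,
\begin{equation}\label{equal}
T_i=0,\qquad s_1+s_2+s_3+s_4=0,\qquad|s_i|=m_P .
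\end{equation}
The last equality says that just one line of $F_i$ passes through $P$, and that
its multiplicity is $m_P$. Thus any two lines from different fibers have the same
multiplicity, and so all the lines have a common multiplicity $m$. Then $F_1$
and $F_2$ are $m$-th powers, and every fiber splits into $m$ factors. Therefore
$m=1$, and transversality follows from Lemma \ref{base}(i).

For (i), suppose that $F_4$ and $F_5$ are both special. By (ii) they are
completely reducible. With $k=5$, Proposition \ref{count}(ii) makes every $E_P$
positive, contrary to Proposition \ref{count}(i).
\end{proof}

The remaining equalities in \eqref{equal} determine the pencil.

\begin{cor}\label{hesse}
In the situation of Theorem \ref{main}(ii) we have $d=3$, and in suitable
coordinates $\mathcal P$ is spanned by $xyz$ and $x^3+y^3+z^3$.
\end{cor}
\begin{proof}
For $P\in B$ let $a_i$ be a unit equation of the line of $F_i$ through $P$. Put
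$$D_{ij}=|\det(a_i,a_j)|^2=1-|\langle a_i,a_j\rangle|^2=\tfrac12(1-s_i\cdot s_j),$$
where the determinant is taken in an orthonormal basis of $W$. From
$\sum s_i=0$ we get
$$D_{12}=D_{34},\quad D_{13}=D_{24},\quad D_{14}=D_{23},\quad
D_{12}+D_{13}+D_{14}=2 .$$
By Lemma \ref{base}(i), the four lines have the same cross-ratio as the four
fibers have in $\mathcal P$. So the ratios
$D_{12}D_{34}:D_{13}D_{24}:D_{14}D_{23}$ do not depend on $P$, and hence neither
do the $D_{ij}$. Since $\tr T_iT_j=0$, it follows that
$|\langle a,b\rangle|^2=\frac13$ for all unit factors $a$ of $F_i$ and $b$ of
$F_j$, $i\neq j$.

In other words, the real spans of the four sets
$\{\pi_a-\frac13I:a\in\mathcal A_i\}$ are mutually orthogonal. They lie in the
$8$-dimensional space of traceless self-adjoint operators, so one of them, say
the first, has dimension at most $2$. As $T_1=0$, the list $\mathcal A_1$
contains a basis $x,y,z$ of $V$. The projections $\pi_x,\pi_y,\pi_z$ are linearly
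independent, so every $\pi_a$ with $a\in\mathcal A_1$ is a combination of them.
The rank of such a combination is the number of its non-zero coefficients.
Since $F_1$ is reduced, we conclude that $F_1=xyz$ up to a scalar, and $d=3$.

Now $T_i=0$ means that the factors of each $F_i$ are mutually orthogonal. Take
$x,y,z$ of length $1$. Each factor of $F_2$ has three coefficients of equal
modulus, and after changing the phases of $x,y,z$ one factor is $x+y+z$.
Orthogonality forces the other two to be $x+\omega y+\omega^2z$ and
$x+\omega^2y+\omega z$. Thus $F_2$ is proportional to $x^3+y^3+z^3-3xyz$.
\end{proof}

The proof depends on positivity, and in characteristic $p\geq5$ there are nets
with five classes (see \cite{KNP}). The following question, suggested by a
remark in that paper, is therefore beyond our method.

\medskip
{\bf Problem.}
Does Theorem \ref{main} hold over an algebraically closed field of
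characteristic $p>d$?

\end{document}
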